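# The Galois action on the stable completed homology of Siegel modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the action of the absolute Galois group of $\mathbb Q$ on the stable completed homology of Siegel modular varieties, in every degree, for every tame level and at every prime $p$. This homology is that of an infinite loop space, which we build from real $K$-theory and the augmentation ideal of a Galois group. The action is computed by testing on abelian varieties with cyclotomic automorphisms. As a consequence, completed homology contains extensions of Tate twists which are not de Rham. We also determine the action at level one for $p=2$, the prime excluded from the theorem of Feng, Galatius and Venkatesh.

## 1. Introduction

In 1974 A. Borel [Bo] computed the rational homology of the symplectic group in the limit of large genus:
$$\varinjlim_g H_*(\mathrm{Sp}_{2g}(\mathbb Z),\mathbb Q)=\mathbb Q[x_2,x_6,x_{10},\dots].$$
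The homology of $\mathrm{Sp}_{2g}(\mathbb Z)$ is also that of the moduli stack $\mathscr A_g$ of principally polarized abelian varieties. With finite or $p$-adic coefficients it is therefore a representation of $G_{\mathbb Q}=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. On Borel's classes one sees only powers of the cyclotomic character. The problem is to describe the action with finite coefficients, where much more appears.

The natural setting includes level structures. Fix a prime $p$ and a finite set of primes $S\ni p$, and let $N$ run through the powers of $\prod_{\ell\in S}\ell$. Let $\mathscr A_g(N)$ classify principally polarized abelian varieties $A$ with a symplectic isomorphism $A[N]\simeq(\mathbb Z/N)^g\times\mu_N^g$. It is defined over $\mathbb Q$, and its complex points form a classifying space for the principal congruence subgroup $\Gamma_g(N)$. The *stable completed homology* is the Galois module
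$$\widetilde H_*(\mathbb Z/p^m):=\varinjlim_g\varprojlim_N H_*\big(\mathscr A_g(N)_{\overline{\mathbb Q}},\mathbb Z/p^m\big).$$

The first results on the problem are due to Feng, Galatius and Venkatesh [FGV], who posed it at level one. For odd $p$ they computed the action on the groups $\mathrm{KSp}_*(\mathbb Z;\mathbb Z_p)$. In degree $4k-2$ they found the universal extension of $\mathbb Z_p(2k-1)$ by a trivial module, among extensions unramified outside $p$ and split at $p$. They treat neither $p=2$ nor level structures. Stable completed homology was studied for $\mathrm{SL}_n$ by Calegari–Emerton [CE], Calegari [Ca] and Randal-Williams [RW]. In that setting Galois cohomology groups appear, but there is no Galois action.

To state our answer, let $G$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $S\cup\{\infty\}$. Let $I\subset\mathbb Z_p[[G]]$ be the augmentation ideal, and let $\Lambda^-=\mathbb Z_p[[\mathbb Z_p^\times]]/(1+[-1])$. This ring receives $\mathbb Z_p[[G]]$ through the cyclotomic character. It is also the endomorphism ring of the $p$-complete spectrum $\Sigma^2KO$. We prove that $\widetilde H_*$ is the homology of $\Omega^\infty X$, where
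$$X\;\simeq\;\tau_{\ge2}\Big(\big(I\,\widehat\otimes_{\mathbb Z_p[[G]]}\Lambda^-\big)\otimes_{\Lambda^-}\Sigma^2KO\Big),\tag{1}$$
and that **the Galois group acts by left multiplication on $I$** (Theorem 6.0.1). This determines each Galois automorphism up to homotopy, and hence its action on homology in all degrees. When $p=2$ and $S\neq\{2\}$, one explicit local datum at each odd $\ell\in S$ must be added to the description.

Here are three consequences, proved in Section 7.

- For odd $p$, the group $\pi_{4k-2}X$ is the universal extension of $\mathbb Z_p(2k-1)$ by a trivial $G$-module, with no condition at $p$.
- Rationally, $\widetilde H_*$ is a symmetric algebra on two-dimensional representations, none of which is de Rham.
- If $S=\{p\}$ and $p$ is regular, or $S=\{2\}$, then $\widetilde H_*$ is the homology of $\mathrm{Sp}/\mathrm U\times\mathrm{Sp}/\mathrm U$.

In the same section we settle the case $p=2$ at level one (Theorem 7.3.1). There the action on $\mathrm{KSp}_{8j+3}(\mathbb Z;\mathbb Z_2)$ is non-trivial, whereas for odd $p$ it is trivial in all odd degrees.

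The idea of testing on abelian varieties with an action of $\mu_{p^n}$ is taken from [FGV]. It cannot be applied directly, because a level structure destroys all automorphisms. We use instead pairs of varieties whose Tate modules are isomorphic. To each $\tau\in G_{\mathbb Q}$ we attach the pair $(\tau A\times A',\,A\times\tau A')$, where the CM types of $A$ and $A'$ differ in one place. Its class turns out to be the element $\tau-1$ of $I$.

Several other ingredients have precedents. Section 3 follows Calegari's argument for $\mathrm{SL}_n$ and uses Suslin's universal homotopy [Su]. The description of $K(1)$-local spectra by Iwasawa modules goes back to Dwyer–Mitchell [DM]. The link between relative $K$-theory and Poitou–Tate duality is found in [Ca] and [BM]. Pan and Petrov have announced a relation between odd-degree characteristic classes of $p$-adic local systems and Hodge bundles. The rational non-splitting of Section 7 is a phenomenon of the same kind, although we do not use their work.

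## 2. Iwasawa modules and real $K$-theory

We regard $\overline{\mathbb Q}$ as a subfield of $\mathbb C$ and write $c$ for complex conjugation. Let $\chi:G\to\mathbb Z_p^\times$ be the cyclotomic character and $G_\infty$ its kernel. Put
$$\Lambda=\mathbb Z_p[[\mathbb Z_p^\times]],\qquad \iota=[-1],\qquad\Lambda^\pm=\Lambda/(1\mp\iota).$$
The group $G$ acts on these rings through $[\chi]$. Each of $\Lambda^\pm$ is a finite product of copies of $\mathbb Z_p[[T]]$, with a single factor if $p=2$. There are exact sequences
$$0\to\Lambda^\pm\xrightarrow{1\pm\iota}\Lambda\to\Lambda^\mp\to0.\tag{2}$$

**Definition 2.0.1.** Let $J=I\,\widehat\otimes_{\mathbb Z_p[[G]]}\Lambda^-$, with $G$ acting by left multiplication on $I$. Put $\delta(\tau)=(\tau-1)\otimes1$.

These elements satisfy
$$\delta(\sigma\tau)=\delta(\sigma)[\chi(\tau)]+\delta(\tau),\qquad\sigma\,\delta(\tau)=\delta(\sigma\tau)-\delta(\sigma).\tag{3}$$
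The map $\delta$ is the universal continuous map from $G$ to a profinite $\Lambda^-$-module satisfying the first identity. Let $\mathfrak a\subset\Lambda^-$ be the image of the augmentation ideal, so that $\Lambda^-/\mathfrak a=\mathbb Z_p/2$. There is an exact sequence
$$0\to H_1(G,\Lambda^-)\to J\to\mathfrak a\to0.\tag{4}$$

Let $\mathfrak X=H_1(G,\Lambda)$ be the maximal abelian pro-$p$ quotient of $G_\infty$. It is a finitely generated $\Lambda$-module, with $x[\chi(\tau)]=\tau^{-1}x\tau$. The restriction of $\delta$ to $G_\infty$ induces the natural map $\mathfrak X\to H_1(G,\Lambda^-)$.

**2.1.** Put $\mathbb Z_S=\prod_{\ell\in S}\mathbb Z_\ell$ and $\mathbb Q_S=\prod_{\ell\in S}\mathbb Q_\ell$. For a finite $p$-primary $G$-module $M$, let $H^s_c(M)$ be the cohomology of the fiber of
$$R\Gamma(\mathbb Z[1/S],M)\to R\Gamma(\mathbb Q_S\times\mathbb R,M).$$
We use ordinary cohomology at $\mathbb R$. These groups are finite and vanish unless $s=1,2,3$. We extend them to profinite $M$ by passing to the limit. Using Tate cohomology at $\mathbb R$ would not change them for $s\ge2$, so Poitou–Tate duality [Mi1, I.4 and II.3] gives
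$$H^s_c(M)\simeq H_{3-s}(G,M(-1)),\qquad s=2,3.\tag{5}$$

We also need the vanishing
$$H^2(G_\infty,\mathbb Z/p)=0.\tag{6}$$
It follows from the weak Leopoldt theorem for the cyclotomic tower and the Ferrero–Washington theorem [FW]; see [NSW, §10.4 and §11.3].

**Lemma 2.1.1.**

*(i) Let $M$ be $\Lambda^+$, $\Lambda^-(1)$ or $\Lambda^-(1)/p$. Then the boundary map $M=H^0(\mathbb R,M)\to H^1_c(M)$ is bijective.*

*(ii) The module $H^2_c(\Lambda^-(1))\simeq H_1(G,\Lambda^-)$ has no $\mathbb Z_p$-torsion, and $H_c^2(\Lambda(1))\simeq H_1(G,\Lambda)$ surjects onto it.*

*Proof.* In each case $c$ acts trivially on $M$. Every decomposition group at $\ell\in S$ has open image under $\chi$. If $a\in1+2p\mathbb Z_p$ and $a\ne1$, then $a^j[a]-1$ is a non-zero-divisor on $\Lambda^\pm$ and on $\Lambda^\pm/p$. Hence no twist of these modules has non-zero invariants over $\mathbb Q_\ell$.

For (i) it remains to show that $H^1(G,M)$ injects into local cohomology. By (2) and the vanishing of invariants, we may replace $M$ by $\Lambda$, $\Lambda(1)$ or $\Lambda(1)/p$. The first two are isomorphic $G$-modules, via $[a]\mapsto a[a]$. For $\Lambda(1)/p^m$, the kernel of localization is dual to a subgroup of $H^2(G_\infty,\mathbb Z/p^m)$, by Poitou–Tate duality and Shapiro's lemma. It vanishes by (6).

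By (i), the map $H^1_c(\Lambda^-(1))\to H^1_c(\Lambda^-(1)/p)$ is onto. So $H^2_c(\Lambda^-(1))$ has no $p$-torsion. Finally, (2) identifies the cokernel of $H_1(G,\Lambda)\to H_1(G,\Lambda^-)$ with the kernel of $H_0(G,\Lambda^+)\to H_0(G,\Lambda)$. The latter map is multiplication by $2$ on $\mathbb Z_p$. ∎

**2.2.** The spectra $KU$, $KO$ and $KSp=\Sigma^4KO$ of topological $K$-theory are always $p$-completed. We write $L$ for $K(1)$-localization, $[V,E]_t=\pi_t\mathrm{Map}(V,E)$, and $[V,E]=[V,E]_0$. Put
$$P=\Sigma^2KO.$$

We recall some standard facts (see [Ho] for the operations). One has $[KU,KU]_t=\Lambda\otimes\pi_tKU$, where $[a]$ is the Adams operation $\psi^a$. For $E=KO$ or $KU$ one has $[KO,E]_t=\Lambda^+\otimes\pi_tE$. The $K(1)$-local sphere lies in the thick subcategory generated by $KU$. Bott periodicity gives cofiber sequences
$$KO\xrightarrow{u}KU\xrightarrow{\rho}P,\qquad P\to KU\xrightarrow{q}KSp.\tag{7}$$
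Here $q$ is quaternionification, $\rho$ is the double suspension of the realification $r$, and $ur=1+\psi^{-1}$.

Since $KU=KO\wedge C\eta$, we have $\mathrm{Map}(KU,KO)=\mathrm{Map}(KO,\Sigma^{-2}KU)$. Thus $[KU,KO]_t=0$ for odd $t$. It follows that $q$ is surjective on $[KU,-]_*$, and that the forgetful map $KSp\to KU$ is injective on $[KU,-]_*$. Their composite is $1+\psi^{-1}$. Letting $G$ act on the target $KU$ by $\psi^\chi$, we find
$$[KU,KU]_2=\Lambda(1),\qquad[KU,KSp]_2=\Lambda^-(1),\qquad[KU,KSp]_0=\Lambda^+.\tag{8}$$
In the last two cases $q$ induces the natural projection.

We make $[KU,E]$ a $\Lambda$-module by precomposition.

**Lemma 2.2.1.** *Suppose $[P,E]_{-1}=[P,E]_{-3}=0$. Then $[KU,E]_t=0$ for odd $t$. If moreover $\iota$ acts on $[KU,E]$ as $-1$, then $\rho^*:[P,E]\to[KU,E]$ is bijective.*

*Proof.* The first sequence in (7) gives exact sequences
$$[P,E]_{t-1}\to[P,E]_t\xrightarrow{\rho^*}[KU,E]_t\xrightarrow{u^*}[KO,E]_t=[P,E]_{t-2}.$$
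The case $t=-1$ proves the first assertion. The case $t=0$ shows that $\rho^*$ is injective. The case $t=-2$ shows that $r^*:[KO,E]\to[KU,E]$ is injective. If $r^*u^*=1+\iota$ vanishes, then $u^*=0$, and so $\rho^*$ is onto. ∎

The lemma applies to $E=P$, for which $[KU,P]=\Lambda^-\cdot\rho$. It identifies the ring $[P,P]$ with $\Lambda^-$. Each finitely generated projective $\Lambda^-$-module $Q$ therefore defines a retract $P(Q)$ of a finite sum of copies of $P$.

**Definition 2.2.2.** Let $M$ be a finitely generated $\Lambda^-$-module without $\mathbb Z_p$-torsion. By the Auslander–Buchsbaum formula it has a projective resolution $0\to Q_1\to Q_0\to M\to0$. Let $P(M)$ be the cofiber of $P(Q_1)\to P(Q_0)$.

This is the tensor product in (1). We have $[P,P(M)]=[KU,P(M)]=M$, and $[KU,P(M)]_t=0$ for odd $t$.

**Proposition 2.2.3.** *Let $M$ be as above.*

*(i) Let $E$ be $K(1)$-local, with $[P,E]_{-1}=[P,E]_{-3}=0$ and $[KU,E]=M$. Then there is an equivalence $P(M)\simeq E$ inducing the identity on $M$.*

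*(ii) Composition gives an isomorphism $M\otimes_\Lambda\mathbb Z_p(2k-1)\simeq\pi_{4k-2}P(M)$.*

*(iii) If $p$ is odd or $M$ is projective, then $[P(M),P(M)]=\mathrm{End}_\Lambda(M)$.*

*Proof.* (i) By Lemma 2.2.1, the map $Q_0\to M$ comes from a map $P(Q_0)\to E$ which is null on $P(Q_1)$. An extension to $P(M)$ induces an isomorphism on $[KU,-]_*$. It is therefore an equivalence.

(ii) We have $\pi_{4k-3}P=0$. Also $\pi_{4k-2}P\simeq\mathbb Z_p$, with $[a]$ acting by $a^{2k-1}$, because $\rho$ is rationally bijective in this degree. Now use the long exact sequence.

(iii) There is an exact sequence
$$[P(Q_1),P(M)]_1\to[P(M),P(M)]\to\mathrm{End}_\Lambda(M)\to0.$$
For odd $p$ the first term vanishes, since $[P,P]_1=0$ and $Q_1\to Q_0$ is injective. For projective $M$ we may take $Q_1=0$. ∎

## 3. Completed symplectic $K$-theory

For a commutative ring $R$, let $\mathrm{KSp}(R)$ be the connective spectrum obtained by group completion of $\coprod_gB\mathrm{Sp}_{2g}(R)$. For the rings used below, the identity component $B\mathrm{Sp}(R)^+$ is simply connected. In this section homology has coefficients in $\mathbb F_p$ unless stated otherwise.

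We use $p$-profinite completion [Mo]. A map of $p$-profinite spaces is an equivalence if it is an isomorphism on cohomology. For nilpotent spaces with degreewise finite homology, this completion carries the same information as the usual $p$-completion. It preserves fiber sequences of such spaces with simply connected base.

**3.1.** Let $\mathscr B_{g,N}$ be the stack over $\mathbb Q$ of finite étale group schemes locally isomorphic to $(\mathbb Z/N)^{2g}$, equipped with a perfect alternating pairing into $\mu_N$. Taking $N$-torsion is a symmetric monoidal functor
$$\coprod_g\mathscr A_g\to\coprod_g\mathscr B_{g,N}.$$
On complex points, after group completion, it induces $\mathrm{KSp}(\mathbb Z)\to\mathrm{KSp}(\mathbb Z/N)$.

The iterated bar constructions of these monoids are simplicial stacks over $\mathbb Q$. By the étale comparison theorem, $G_{\mathbb Q}$ acts compatibly on their $p$-profinite completions. Hence $\mathrm{KSp}(\mathbb Z)^\wedge_p\to\mathrm{KSp}(\mathbb Z/N)^\wedge_p$ is a map of spectra with $G_{\mathbb Q}$-action. On the source this is the action of [FGV], whose construction does not depend on the parity of $p$.

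**Definition 3.1.1.** The *completed symplectic $K$-theory spectrum* is
$$X=\operatorname{holim}_N\ \mathrm{fib}\big(\mathrm{KSp}(\mathbb Z)^\wedge_p\to\mathrm{KSp}(\mathbb Z/N)^\wedge_p\big),$$
with its action of $G_{\mathbb Q}$.

**3.2.** Write $\mathrm{Sp}_{2g}(R,\mathfrak n)$ for the congruence subgroup of an ideal $\mathfrak n$.

**Lemma 3.2.1.** *Let $\mathfrak n_1\supseteq\mathfrak n_2\supseteq\cdots$ be ideals of $R$. Suppose that the inverse system $H_j(\mathfrak n_i)$ is pro-zero for every $j>0$. Then, for $g\geq 1$, the elementary subgroup of $\mathrm{Sp}_{2g+2}(R)$ fixes every element in the image of*
$$\varprojlim_iH_*(\mathrm{Sp}_{2g}(R,\mathfrak n_i))\to\varprojlim_iH_*(\mathrm{Sp}_{2g+2}(R,\mathfrak n_i)).$$

*Proof.* Let $U$ be the unipotent radical of the stabilizer of one of the two new basis vectors. Then $U(\mathfrak n_i)$ is a central extension of $\mathfrak n_i^{2g}$ by $\mathfrak n_i$, so its reduced homology is pro-zero. The projection
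$$\mathrm{Sp}_{2g}(R,\mathfrak n_i)\ltimes U(\mathfrak n_i)\to\mathrm{Sp}_{2g}(R,\mathfrak n_i)$$
is therefore an isomorphism on $\varprojlim H_*$. Conjugation by $U(R)$ preserves the source and commutes with the projection. So $U(R)$ fixes the image in question pointwise. The two choices of $U(R)$ generate the elementary subgroup. ∎

**Proposition 3.2.2.** *The map $\varinjlim_NH^d(\mathrm{Sp}(\mathbb Z/N))\to H^d(\mathrm{Sp}(\mathbb Z_S))$ is an isomorphism of finite groups, where $\mathrm{Sp}(\mathbb Z_S)$ is discrete. Consequently*
$$X\simeq\mathrm{fib}\big(\mathrm{KSp}(\mathbb Z)\to\mathrm{KSp}(\mathbb Z_S)\big)^\wedge_p.$$

*Proof.* We follow the method of [Su]. By the Künneth formula it suffices to treat one prime $\ell$. Fix $g$. Let $(\mathcal O_d,\mathfrak m_d)$ be the henselization at the identity of the $\mathbb Q_\ell$-variety $\mathrm{Sp}_{2g}^d$.

By rigidity [Ka], the map $\mathrm{Sp}(\mathcal O_d)\to\mathrm{Sp}(\mathbb Q_\ell)$ is a homology isomorphism. Since $\mathfrak m_d$ is a $\mathbb Q$-vector space, Lemma 3.2.1 shows that $\mathrm{Sp}(\mathbb Q_\ell)$ acts trivially on the homology of the kernel $\mathrm{Sp}(\mathcal O_d,\mathfrak m_d)$. The Hochschild–Serre spectral sequence then shows that this kernel is acyclic.

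The tautological matrices define a $d$-chain $u_d$ in the bar complex of $\mathrm{Sp}(\mathcal O_d,\mathfrak m_d)$. Let $\partial_i:\mathrm{Sp}_{2g}^d\to\mathrm{Sp}_{2g}^{d-1}$ be the face maps. Starting from $c_0=0$, we can choose $(d+1)$-chains $c_d$ with
$$\partial c_d=u_d-\sum_i(-1)^i\partial_i^*c_{d-1},$$
because the right side is a cycle by induction.

The chains $c_1,\dots,c_d$ involve finitely many matrices, all in some $\mathrm{Sp}_{2g'}$. These matrices are germs of continuous functions, equal to $1$ at the identity. Given $j$, we may therefore evaluate them on tuples from $\mathrm{Sp}_{2g}(\mathbb Z_\ell,\ell^k)$, for $k$ large, with values in $\mathrm{Sp}_{2g'}(\mathbb Z_\ell,\ell^j)$. This gives a null-homotopy of the inclusion of these groups in degrees $1,\dots,d$. Thus, if
$$C^b(g)=\varinjlim_kH^b(\mathrm{Sp}_{2g}(\mathbb Z_\ell,\ell^k)),$$
the inverse system $\{C^b(g)\}_g$ is pro-zero for $b>0$.

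The spectral sequences
$$H^a_{\rm cts}(\mathrm{Sp}_{2g}(\mathbb Z_\ell),C^b(g))\Rightarrow H^{a+b}(\mathrm{Sp}_{2g}(\mathbb Z_\ell))$$
now show that continuous and discrete cohomology are pro-isomorphic as systems in $g$. Both systems are eventually constant, since homological stability holds for $\mathbb Z_\ell$ and all its quotients in a common range [MvdK]. Continuous cohomology of a compact $\ell$-adic Lie group is finite in each degree. This proves the first assertion. The second follows by $p$-profinite completion. ∎

**Proposition 3.2.3.** *There is a $G_{\mathbb Q}$-equivariant isomorphism $\widetilde H_*(\mathbb Z/p^m)\simeq H_*(\Omega^\infty X,\mathbb Z/p^m)$. Moreover $\pi_0X=\pi_1X=0$.*

*Proof.* Let $\Phi_N$ be the fiber of $B\mathrm{Sp}(\mathbb Z)^+\to B\mathrm{Sp}(\mathbb Z/N)^+$. By Proposition 3.2.2, the space $\Omega^\infty X$ is connected, has degreewise finite homology, and satisfies $H_*(\Omega^\infty X)=\varprojlim H_*(\Phi_N)$.

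The stack $\mathscr A_g(N)$ is the fiber of $\mathscr A_g\to\mathscr B_{g,N}$ over a rational point. After completion it therefore maps equivariantly to a translate of $\Phi_N$. Since $\Phi_N$ is connected, translation back to $\Phi_N$ is canonical on homology. We obtain an equivariant map $\widetilde H_*\to H_*(\Omega^\infty X)$. It suffices to prove that it is bijective for $m=1$.

Put $\widetilde H_b(g)=\varprojlim_NH_b(\Gamma_g(N))$. Taking the limit over $N$ and then the colimit over $g$ gives a map between two spectral sequences. Both converge to $H_*(\mathrm{Sp}(\mathbb Z))$, and the map on $E^2$ is
$$\varinjlim_gH^{\rm cts}_a\big(\mathrm{Sp}_{2g}(\mathbb Z_S),\widetilde H_b(g)\big)\to\Big(\varprojlim_NH_a(\mathrm{Sp}(\mathbb Z/N))\Big)\otimes H_b(\Omega^\infty X).$$
The limits are exact because the groups at finite level are finite.

Since $p\in S$, Lemma 3.2.1 applies to the ideals $N\mathbb Z$. By density, $\mathrm{Sp}_{2g+2}(\mathbb Z_S)$ acts trivially on the image of $\widetilde H_b(g)$ in $\widetilde H_b(g+1)$. By uniform homological stability, the source above is therefore $\big(\varprojlim_NH_a(\mathrm{Sp}(\mathbb Z/N))\big)\otimes\widetilde H_b$. Zeeman's comparison theorem gives the isomorphism.

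Finally, $\widetilde H_1(g)=0$ for $g\ge3$, by the congruence subgroup property [BMS] and the perfectness of $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$. So the finitely generated $\mathbb Z_p$-module $\pi_1X$ vanishes. ∎

## 4. Étale descent

**4.1.** Let $\mathrm{GW}(R)$ be the homotopy-symmetric Grothendieck–Witt spectrum for the duality with sign $-1$. We use the following results.

(a) There is a fiber sequence $K(R)_{hC_2}\to\mathrm{GW}(R)\to\mathbf L(R)$, which splits naturally after inverting $2$. For $R=\mathbb Z$ or $\mathbb Z_\ell$ one has $\tau_{\ge0}\mathrm{GW}(R)=\mathrm{KSp}(R)$. The fibers of $\mathrm{GW}(\mathbb Z)\to\mathrm{GW}(\mathbb Z[1/S])$ and $\mathrm{GW}(\mathbb Z_S)\to\mathrm{GW}(\mathbb Q_S)$ agree, by localization and dévissage. See [C+].

(b) Let $R$ be $\mathbb Z[1/S]$, $\mathbb Q_\ell$ or $\mathbb R$. The cofiber of $K(R)^\wedge_p\to LK(R)$ has homotopy in degrees $\le0$. The functor $\mathcal K=LK$ is an étale hypersheaf over $R$, and it is the limit of its Postnikov tower. Its stalks are $KU$, with Galois action $\psi^\chi$. These are the Quillen–Lichtenbaum, Thomason and Gabber–Suslin theorems; see [CM].

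(c) If $p=2$, then $\mathrm{GW}(R)^\wedge_2\simeq(K(R)^\wedge_2)^{hC_2}$ for these rings and for finite fields of odd order [BKSØ].

(d) One has $LK(\mathbb R)=KO$, $L\mathrm{GW}(\mathbb R)=KU$ and $L\mathrm{GW}(\mathbb C)=KSp$ [Su], [Ka]. Both $L\mathrm{GW}(\mathbb R)\to L\mathrm{GW}(\mathbb C)$ and the hyperbolic map $LK(\mathbb C)\to L\mathrm{GW}(\mathbb C)$ are $q$.

Define
$$Y=\mathrm{fib}\big(L\mathrm{GW}(\mathbb Z[1/S])\to L\mathrm{GW}(\mathbb Q_S)\big),\qquad K_S=\mathrm{fib}\big(LK(\mathbb Z[1/S])\to LK(\mathbb Q_S)\big).$$
Define $Y_c$ and $K_c$ in the same way, with $\mathbb Q_S\times\mathbb R$ in place of $\mathbb Q_S$. There is a forgetful map $b:Y\to K_S$, and there are fiber sequences
$$Y_c\to Y\xrightarrow{h}KU,\qquad K_c\to K_S\to KO.\tag{9}$$

**Lemma 4.1.1.** *We have $X\simeq\tau_{\ge2}Y$, $\pi_1Y=0$ and $Y_c\simeq K_c^{hC_2}$. In particular $Y=LX$ and $[X,X]=[Y,Y]$.*

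*Proof.* Suppose first that $p=2$. By (b) and (c), we have $L\mathrm{GW}(R)=LK(R)^{hC_2}$, and the cofiber of $\mathrm{GW}(R)^\wedge_p\to L\mathrm{GW}(R)$ lies in degrees $\le0$.

For odd $p$ use the splitting in (a). After inverting $2$, the spectrum $\mathbf L(\mathbb Q_\ell)$ vanishes, and $\mathbf L(\mathbb Z[1/S])\to\mathbf L(\mathbb R)$ is an equivalence. Moreover $\mathbf L(\mathbb R)^\wedge_p\simeq\Sigma^2KO$ is already $K(1)$-local. So the same bound on the cofiber holds, and the $\mathbf L$-theory terms cancel in $Y_c$.

In both cases $Y_c\simeq K_c^{hC_2}$. Also $X\simeq\tau_{\ge1}Y$, by (a) and Proposition 3.2.2. Finally $\pi_1X=0$ by Proposition 3.2.3. ∎

**4.2.** The spectra $K_c$ and $Y_c$ are thus the compactly supported sections of the hypersheaves $\mathcal K$ and $\mathcal K^{hC_2}$. For every spectrum $V$ we get spectral sequences
$$H^s_c([V,KU]_t)\Rightarrow[V,K_c]_{t-s},\qquad H^s_c([V,KSp]_t)\Rightarrow[V,Y_c]_{t-s}.\tag{10}$$

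To construct them, suppose first that $V$ is a finite $p$-torsion spectrum. Homotopy fixed points then commute with stalks, by $K(1)$-local Tate vanishing. The homotopy sheaves are finite, and they are locally constant by rigidity. Hypersheaves are Postnikov complete here, since the cohomological dimension is étale-locally bounded [CM, §2]. This gives spectral sequences of finite groups with three columns.

A general $V$ is $p$-adically a filtered colimit of such spectra, and we pass to the limit. In particular, maps from $V$ into any of the spectra in (9) form profinite groups, and composition is continuous.

By naturality and (d), the composite
$$[V,KU]_t\to[V,Y_c]_{t-1}\to H^1_c([V,KSp]_t)\tag{11}$$
of the connecting map of (9) with the edge map is $q_*$ followed by the boundary map from $H^0(\mathbb R,-)$.

**Proposition 4.2.1.** $[P,Y]_{-1}=[P,Y]_{-3}=0$.

*Proof.* For odd $n$, the group $[P,Y]_n$ is the cokernel of $[P,KU]_{n+1}\to[P,Y_c]_n$. The coefficient group $[P,KSp]_t=\Lambda^+\otimes\pi_{t-2}KO$ vanishes for $t=-1,0,1$.

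Take $n=-3$. By (10), the group $[P,Y_c]_{-3}$ injects into $H^1_c([KO,KSp])$. The map $q_*:\Lambda^+=[KO,KU]\to[KO,KSp]$ is bijective, since $[KO,P]_0=[KO,P]_{-1}=0$. So (11) is bijective, by Lemma 2.1.1(i). The cokernel therefore vanishes.

Take $n=-1$. We have $[P,KSp]_2=\Lambda^-(1)$, by (8) and Lemma 2.2.1. Hence
$$[P,Y_c]_{-1}=H^3_c(\Lambda^-(1))=\mathbb Z_p/2,$$
which settles the case of odd $p$.

Let $p=2$, and restrict along the unit $S^2\to P$. Since $\pi_2KSp=\pi_3KSp=0$, we have $\pi_1Y_c=H^3_c(\mathbb Z_2(2))=\mathbb Z/2$. The restriction $[P,KSp]_2\to\pi_4KSp$ is onto, and $H^3_c$ is right exact. So $[P,Y_c]_{-1}\to\pi_1Y_c$ is bijective. The restriction $[P,KU]\to\pi_2KU$ is also onto. Thus
$$[P,Y]_{-1}\simeq\mathrm{coker}(\pi_2KU\to\pi_1Y_c)=\pi_1Y=0.\qquad∎$$

By (8) and (10),
$$[KU,K_c]=H^2_c(\Lambda(1)),\qquad T:=[KU,Y_c]=H^2_c(\Lambda^-(1)).$$
By (9), these groups inject into $[KU,K_S]$ and $[KU,Y]$ respectively. The hyperbolic map induces the natural projection $\mathrm{hyp}:H^2_c(\Lambda(1))\to T$, and
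$$b(\mathrm{hyp}\,x)=x(1-\iota).\tag{12}$$

**Proposition 4.2.2.** *There is an exact sequence*
$$0\to T\to[KU,Y]\xrightarrow{h}(1-\iota)\mathfrak a\to0.$$
*The module $[KU,Y]$ is finitely generated over $\Lambda^-$ and has no $\mathbb Z_p$-torsion. The map $(b,h):[KU,Y]\to[KU,K_S]\oplus\Lambda$ is injective.*

*Proof.* By Proposition 4.2.1 and Lemma 2.2.1, we have $[KU,Y]_{-1}=0$. So the image of $h$ is the kernel of a surjection $\Lambda\to[KU,Y_c]_{-1}$. By (10), the target is an extension of $H^1_c(\Lambda^+)=\Lambda^+$ by $H^3_c(\Lambda^-(1))=\mathbb Z_p/2$. By (11), the induced map $\Lambda\to\Lambda^+$ is the projection. The image of $h$ is therefore an ideal of $(1-\iota)\Lambda\simeq\Lambda^-$ with quotient $\mathbb Z_p/2$. The only such ideal is $\mathfrak a$.

By Lemma 2.1.1(ii), it follows that $[KU,Y]$ is finitely generated over $\Lambda$ and has no $\mathbb Z_p$-torsion. It is killed by $(1+\iota)^2=2(1+\iota)$, hence by $1+\iota$.

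Since $\mathrm{hyp}$ is onto, (12) shows that $\mathrm{hyp}\circ b=2$ on $T$. So $b$ is injective on $T=\ker h$. ∎

## 5. Classes from complex multiplication

For $n\ge3$ put $F_n=\mathbb Q(\mu_{p^n})$, $O_n=\mathbb Z[\mu_{p^n}]$ and $\Delta_n=(\mathbb Z/p^n)^\times$. Let $B_n=\Sigma^\infty_+B\mu_{p^n}(\mathbb C)$, and let $\varepsilon_n:B_n\to KU$ be given by the tautological character.

The colimit $B_\infty$ is $p$-adically $\Sigma^\infty_+\mathbb{CP}^\infty$. By Segal [Se], the map $\Omega^\infty\Sigma^\infty\mathbb{CP}^\infty\to BU$ has a section. By Bousfield [Bou], the functor $L$ factors through $\Omega^\infty$. Hence $\varepsilon:LB_\infty\to KU$ has a section, which we denote by $s$.

**5.1.** Let $C_n$ be the group of invertible $O_n[1/S]$-modules with a trivialization over $\mathbb Q_S\times\mathbb R$. It is the idèle class group of $F_n$ modulo the local units at finite places outside $S$. The reciprocity map identifies its $p$-completion with the maximal abelian pro-$p$ quotient $\mathfrak X_n$ of $\ker(G\to\Delta_n)$. We normalize its sign so that (14) below holds as written.

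The Brauer group of $O_n[1/S]$ injects into that of $F_n\otimes\mathbb Q_S$. So Kummer theory identifies the same $p$-completion with $H^2_c(\mathbb Z_p[\Delta_n](1))$. Both identifications are compatible with norms. From now on we use the resulting isomorphism
$$[KU,K_c]=H^2_c(\Lambda(1))=\varprojlim\mathfrak X_n=\mathfrak X.\tag{13}$$

Let $M_1,M_2$ be finitely generated projective $O_n[1/S]$-modules, with an $O_n$-linear isomorphism $\varphi:M_1\otimes\mathbb Q_S\simeq M_2\otimes\mathbb Q_S$. Their determinants give an element $\det(M_1,M_2,\varphi)\in\mathfrak X_n$. The choice of archimedean trivialization is irrelevant, because $\mathbb C^\times$ is divisible. Regarded as representations of $\mu_{p^n}$, the same data give a class $[M_1,M_2,\varphi]\in[B_n,K_S]$.

**Lemma 5.1.1.** *The isomorphism (13) is $\Lambda$-linear. If $x\in\mathfrak X$ maps to $\det(M_1,M_2,\varphi)$, then $[M_1,M_2,\varphi]=x\circ\varepsilon_n$.*

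*Proof.* Let $f:\operatorname{Spec}O_n[1/S]\to\operatorname{Spec}\mathbb Z[1/S]$. Restriction of scalars gives a map of sheaves $f_*\mathcal K\to\mathrm{Map}(B_n,\mathcal K)$. The stalk of the source is a product of copies of $KU$ indexed by $j\in\Delta_n$. On the $j$-th copy, the map is multiplication by the character $\zeta\mapsto\zeta^j$, that is, by $\psi^j\varepsilon_n$. Hence $\varepsilon_n^*$ factors on $\pi_2$ as
$$\Lambda(1)\to\mathbb Z_p[\Delta_n](1)=\pi_2f_*\mathcal K\to[B_n,KU]_2.$$
All three sheaves have homotopy in even degrees only. For each of them, $\pi_0$ of the compactly supported sections is therefore $H^2_c(\pi_2)$. So $x\circ\varepsilon_n$ is obtained by restriction of scalars from the image of $x$ in $H^2_c(\pi_2f_*\mathcal K)$.

In the relative $K_0$ of $O_n[1/S]$, a triple has the same class as its determinant. Indeed, the ring is Dedekind and $SK_1$ of a field vanishes. The class of a trivialized line bundle in $H^2_c(\pi_2f_*\mathcal K)$ is its Kummer class. This holds because $B\mathbb G_m\to\Omega^\infty\tau_{\ge1}K$ is the identity on the sheaf $\pi_1=\mathbb G_m$, whose Tate module is $\pi_2\mathcal K$. The second assertion follows.

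Finally, multiplication by $[a]$ on $\mathbb Z_p[\Delta_n]$ is restriction of scalars along the automorphism $\zeta\mapsto\zeta^a$. This acts on idèles by the inverse automorphism. So $[\chi(\tau)]$ acts on $\mathfrak X$ by $x\mapsto\tau^{-1}x\tau$, as in Section 2. ∎

**5.2.** We consider principally polarized abelian varieties over $\overline{\mathbb Q}$ with an action of $O_n$ for which the Rosati involution is complex conjugation. The group $\mu_{p^n}$ then preserves the polarization. Write $T_SA=\prod_{\ell\in S}T_\ell A$.

**Definition 5.2.1.** A *matched pair* $(A_1,A_2,\varphi)$ consists of two such varieties and an $O_n$-linear isomorphism $\varphi:T_SA_1\simeq T_SA_2$ preserving the Weil pairings.

A matched pair gives two maps from $B\mu_{p^n}(\mathbb C)$ to $\mathscr A_g$, with compatible identifications of their images in all $\mathscr B_{g,N}$. It therefore defines a class $[A_1,A_2,\varphi]$ in $[B_n,X]$, and hence in $[B_n,Y]$. By construction,
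$$\begin{aligned}
\sigma[A_1,A_2,\varphi]&=[\sigma A_1,\sigma A_2,\sigma\varphi\sigma^{-1}],\\
b[A_1,A_2,\varphi]&=[H_1A_1,H_1A_2,\varphi],\\
h[A_1,A_2,\varphi]&=[\mathrm{Lie}\,A_1]-[\mathrm{Lie}\,A_2].
\end{aligned}$$
Here $H_1$ is Betti homology with coefficients in $\mathbb Z[1/S]$. The last formula holds because $\mathrm{Lie}\,A$ is $H_1(A,\mathbb R)$ with an invariant positive complex structure.

Every CM type $\Phi\subset\Delta_n$ is realized by such a variety, of dimension $|\Delta_n|/2$. To see this, recall that the different of $O_n$ has a purely imaginary generator $\vartheta$. Choose $\alpha$ in the real subfield $F_n^+$ so that $\alpha/\vartheta$ has the signs prescribed by $\Phi$. Since $F_n/F_n^+$ is ramified at $p$, the norm maps the class group of $F_n$ onto the narrow class group of $F_n^+$. After multiplying $\alpha$ by a totally positive element, we thus find a fractional ideal $\mathfrak b$ with $\alpha\mathfrak b\bar{\mathfrak b}=O_n$. Then $\mathrm{tr}(\alpha x\bar y/\vartheta)$ is a principal polarization of $\mathbb C^\Phi/\mathfrak b$.

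Fix $A$ of a type $\Phi$ containing $1$. Fix $A'$ of the type $\Phi'$ obtained by replacing $1$ with $-1$. Each $\tau\in G_{\mathbb Q}$ induces an $O_n$-linear isomorphism $\tau:T_SA\to T_S(\tau A)$, and likewise for $A'$.

**Lemma 5.2.2.** *There is a matched pair $(\tau A\times A',\,A\times\tau A',\,\varphi)$ such that $\varphi$ has the same determinant over $O_n\otimes\mathbb Z_S$ as $\tau^{-1}\oplus\tau$.*

*Proof.* Choose generators $v,v'$ of $T_SA$ and $T_SA'$ over $O_n\otimes\mathbb Z_S$. The Weil pairings are $\mathrm{tr}(\xi x\bar y)$ and $\mathrm{tr}(w\xi x\bar y)$. Here $\xi$ generates the inverse different and $w=\bar w$ is a unit. The map $\tau$ multiplies Weil pairings by its cyclotomic character $\nu\in\mathbb Z_S^\times$.

Use the bases $(\tau v,v')$ and $(v,\tau v')$. We need an isometry of determinant $1$ between the hermitian forms $\langle\nu,w\rangle$ and $\langle1,\nu w\rangle$. Suppose that
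$$\nu x\bar x+wy\bar y=1$$
has an integral solution. Then $(x,y)$ and $(-w\bar y,\nu\bar x)$ are orthogonal for the first form. They have norms $1$ and $\nu w$, and their determinant is $1$, as required.

It remains to solve the equation at each prime. Away from $p$, every unit of $F_n^+$ is locally a norm. Above an odd $p$, Hensel's lemma gives a solution with $x=\bar x$ and $y=\bar y$. If $p=2$, then $F_n=F_n^+(i)$. The Hilbert symbol of $(\nu,-1)$ over the completion of $F_n^+$ is
$$(\nu,-1)_{\mathbb Q_2}^{[F_n^+:\mathbb Q]}=1,$$
since $n\ge3$. So $\nu$ is the norm of a unit, and we may take $y=0$. ∎

**5.3.** Put $\gamma_\Phi(\tau)=\det(H_1(\tau A),H_1A,\tau^{-1})\in\mathfrak X_n$. Choose lifts $w_j\in G_{\mathbb Q}$ of the elements $j\in\Delta_n$, with $w_1=1$ and $w_{-j}=cw_j$. The fundamental theorem of complex multiplication over $\mathbb Q$, due to Tate and Deligne [Mi2, §4], computes this class as a half transfer:
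$$\gamma_\Phi(\tau)=\prod_{j\in\Phi}w_{\chi(\tau)j}^{-1}\,\tau\,w_j.\tag{14}$$

For $\tau\in G_{\mathbb Q}$ define
$$\kappa(\tau)=c\tau^{-1}c\tau\in\mathfrak X,\qquad e(\tau)=\big(\kappa(\tau),\ ([\chi(\tau)]-1)(1-\iota)\big)\in\mathfrak X\oplus\Lambda.$$
The map $e$ is continuous and factors through $G$. Since $\kappa(\sigma\tau)=\kappa(\tau)\cdot\tau^{-1}\kappa(\sigma)\tau$, we have
$$e(\sigma\tau)=e(\sigma)[\chi(\tau)]+e(\tau).\tag{15}$$

**Proposition 5.3.1.** *For each $\tau\in G_{\mathbb Q}$ there is an element $d(\tau)\in[KU,Y]$ such that*
$$(b,h)(\sigma\,d(\tau))=e(\sigma\tau)-e(\sigma)\qquad\text{for all }\sigma\in G_{\mathbb Q}.$$

*Proof.* Put $w=w_{\chi(\tau)}$. In the ratio of the products (14) for $\Phi$ and $\Phi'$, only the factors with $j=\pm1$ remain. So
$$\gamma_\Phi(\tau)\gamma_{\Phi'}(\tau)^{-1}=(w^{-1}\tau)(w^{-1}c\tau c)^{-1}=(w^{-1}\tau)\,\kappa(\tau)\,(w^{-1}\tau)^{-1}.$$
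Since $w^{-1}\tau$ fixes $F_n$, this is the image of $\kappa(\tau)$ in $\mathfrak X_n$.

Let $x_n\in[B_n,Y]$ be the class of the matched pair of Lemma 5.2.2. Then $\sigma x_n$ is represented by
$$(\sigma\tau A\times\sigma A',\ \sigma A\times\sigma\tau A',\ \sigma\varphi\sigma^{-1}).$$
In additive notation, the determinant of this triple is
$$\gamma_\Phi(\sigma\tau)-\gamma_\Phi(\sigma)-\gamma_{\Phi'}(\sigma\tau)+\gamma_{\Phi'}(\sigma)=\kappa(\sigma\tau)-\kappa(\sigma).$$
The variety $\sigma A$ has type $\chi(\sigma)\Phi$. Hence $[\mathrm{Lie}\,\sigma A]-[\mathrm{Lie}\,\sigma A']=[\chi(\sigma)](1-\iota)\circ\varepsilon_n$. Together with Lemma 5.1.1, this gives
$$(b,h)(\sigma x_n)=\big(e(\sigma\tau)-e(\sigma)\big)\circ\varepsilon_n\qquad\text{for all }\sigma.\tag{16}$$

The solutions of (16) form a non-empty closed subset of the profinite group $[B_n,Y]$. Restriction from $B_{n+1}$ to $B_n$ carries solutions to solutions. By compactness there is a compatible system of solutions, that is, an element $x$ of $[B_\infty,Y]=\varprojlim[B_n,Y]$. Put $d(\tau)=x\circ s$. Since $\varepsilon s=1$, it has the required property. ∎

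## 6. The Galois action

**Theorem 6.0.1.** *Let $p$ be any prime and $S$ any finite set of primes containing $p$. Let $X$ be the spectrum of Definition 3.1.1, so that $\widetilde H_*(\mathbb Z/p^m)=H_*(\Omega^\infty X,\mathbb Z/p^m)$ as Galois modules.*

*(i) There is an equivalence*
$$X\simeq\tau_{\ge2}P(J)$$
*under which $G_{\mathbb Q}$ acts on $[KU,P(J)]=[P,P(J)]=J$ by left multiplication on $I$.*

*(ii) If $p$ is odd, or if $S=\{2\}$, each $\sigma\in G_{\mathbb Q}$ acts on $X$ as the unique homotopy class with this effect on $J$.*

*(iii) Let $p=2$, and put $Z=\prod_{\ell\in S,\ \ell\ne2}\Sigma^{-1}L\mathrm{KSp}(\mathbb F_\ell)$. Then $P(J)\simeq P\oplus P\oplus Z$. The restriction of $\sigma$ to $P\oplus P$ is given by (i). The summand $Z$ is preserved, and $\sigma$ acts on its $\ell$-th factor by multiplying symplectic forms by the mod $\ell$ cyclotomic character.*

*Proof.* (i) Taking $\sigma=1$ in Proposition 5.3.1 gives $(b,h)(d(\tau))=e(\tau)$. By Proposition 4.2.2, the map $(b,h)$ is a continuous injection of profinite groups. So $d$ is continuous and factors through $G$. By (15) and Proposition 5.3.1, it satisfies both identities (3). We obtain a $G_{\mathbb Q}$-equivariant $\Lambda^-$-linear map
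$$\mathbf d:J\to[KU,Y],\qquad\delta(\tau)\mapsto d(\tau).$$

We show that $\mathbf d$ is surjective. The composite $h\mathbf d$ is the surjection $J\to\mathfrak a$ of (4), followed by the isomorphism $\mathfrak a\simeq(1-\iota)\mathfrak a$. It remains to reach $T$. Let $\tau\in G_\infty$ have image $x\in\mathfrak X$. Then $e(\tau)=(x(1-\iota),0)$, so $d(\tau)=\mathrm{hyp}(x)$ by (12). The map $\mathrm{hyp}$ is onto $T$, by Lemma 2.1.1(ii).

We show that $\mathbf d$ is injective. Its kernel lies in $H_1(G,\Lambda^-)$. By Lemma 2.1.1(ii), every element of this group is $\delta(x)$ for some $x\in\mathfrak X$. If $\mathbf d\,\delta(x)=0$, then applying $b$ gives $x(1-\iota)=0$. Hence $2\delta(x)=\delta(x)(1-\iota)=0$. The same lemma says that $H_1(G,\Lambda^-)$ has no $\mathbb Z_p$-torsion, so $\delta(x)=0$.

Thus $J\simeq[KU,Y]$. By Propositions 4.2.1, 4.2.2 and 2.2.3(i), we have $Y\simeq P(J)$. Now (i) follows from Lemma 4.1.1.

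(ii) Since $[X,X]=[Y,Y]$, this follows from Proposition 2.2.3(iii). For $S=\{2\}$ we use that $J$ is free of rank $2$. This is shown in §7.2, using only (i).

(iii) Forgetting the odd part of the level gives an equivariant map from $Y$ to the corresponding spectrum for $\{2\}$, which is $P\oplus P$. For odd $\ell$, the map $\mathrm{Sp}(\mathbb Z/\ell^k)\to\mathrm{Sp}(\mathbb F_\ell)$ is a mod $2$ homology isomorphism. So the fiber is $Z$. The action on $Z$ comes from the stacks $\mathscr B_{g,\ell}$. On their geometric points, $\sigma$ composes the pairing with its action on $\mu_\ell$, as stated.

By (c) of §4.1 and descent over $\mathbb F_\ell$, the group $[P,L\mathrm{KSp}(\mathbb F_\ell)]$ is built from $H^0(\mathbb F_\ell,[P,KSp]_0)$ and $H^1(\mathbb F_\ell,[P,KSp]_1)$. Both coefficient groups vanish. So the connecting map $P\oplus P\to\Sigma Z$ is null, and the sequence splits. ∎

**Remark 6.0.2.** The theorem describes each $\sigma$ up to homotopy, which is all that is needed for homology and homotopy groups. We make no claim about the higher coherences of the action.

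## 7. Extensions of Tate twists and special cases

**7.1.** Theorem 6.0.1(i) and Proposition 2.2.3(ii) give the following.

**Corollary 7.1.1.** *For $k\ge1$ there is an isomorphism of Galois modules $\pi_{4k-2}X\simeq I\,\widehat\otimes_{\mathbb Z_p[[G]]}\mathbb Z_p(2k-1)$. Hence there is an exact sequence*
$$0\to H_1(G,\mathbb Z_p(2k-1))\to\pi_{4k-2}X\to2\,\mathbb Z_p(2k-1)\to0,$$
*with trivial action on the first term. For odd $p$, this is the universal extension of $\mathbb Z_p(2k-1)$ by a profinite $\mathbb Z_p$-module with trivial $G$-action.*

Indeed, the unique map to any other such extension sends $(\sigma-1)\otimes m$ to $\sigma\tilde m-\tilde m$, where $\tilde m$ is a lift of $m$.

**Corollary 7.1.2.** *For every $p$ there is a Galois-equivariant isomorphism*
$$\Big(\varprojlim_m\widetilde H_*(\mathbb Z/p^m)\Big)\otimes\mathbb Q\simeq\mathrm{Sym}\Big(\bigoplus_{k\ge1}V_k\Big).$$
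*Here $V_k$ lies in degree $4k-2$ and is an extension of $\mathbb Q_p(2k-1)$ by $\mathbb Q_p$. Its restriction to $G_{\mathbb Q_p}$ is neither split nor de Rham.*

*Proof.* Put $V_k=\pi_{4k-2}X\otimes\mathbb Q$. The rational homotopy of $P(J)$ lies in degrees $4k-2$ and $4k-1$. For $k\geq1$, the groups $K_{4k-1}(\mathbb Z[1/S])$ and $K_{4k}(\mathbb Q_\ell;\mathbb Z_p)$ are finite. So $\pi_{4k-1}Y$ is rationally zero, by §4.1. The Milnor–Moore theorem gives the symmetric algebra.

By Borel and Soulé [So], we have $H^*(G,\mathbb Q_p(2k))=0$. Therefore
$$H^2_c(\mathbb Q_p(2k))\simeq H^1(\mathbb Q_S,\mathbb Q_p(2k))=H^1(\mathbb Q_p,\mathbb Q_p(2k)),$$
which has dimension one. By (5) and local duality, this says that
$$H_1(G_{\mathbb Q_p},\mathbb Q_p(2k-1))\to H_1(G,\mathbb Q_p(2k-1))$$
is an isomorphism of lines. By Corollary 7.1.1, this map is the extension class of $V_k$ restricted to $G_{\mathbb Q_p}$. So the restriction does not split. It is not de Rham, because $H^1_g(\mathbb Q_p,\mathbb Q_p(1-2k))=0$ [BlK, Example 3.9]. ∎

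**7.2. Case $S=\{p\}$, with $p$ regular or $p=2$.** The preceding proof shows that $J\otimes_{\Lambda^-}\mathbb Q_p(2k-1)$ has dimension $2$. It also shows that $\mathrm{Tor}_1^{\Lambda^-}(J,\mathbb Q_p(2k-1))=\pi_{4k-1}X\otimes\mathbb Q$ vanishes. So $J$ has rank $2$ over each factor of $\Lambda^-$.

The residue fields of $\Lambda^-$ are the modules $\mathbb F_p(i)$ with $i$ odd. Put $h_j=\dim H_j(G,\mathbb F_p(i))$. Then
$$\dim J\otimes_\Lambda\mathbb F_p(i)=h_1+1-h_0.$$
For $p=2$ we have $h_0=1$ and $h_1=2$. For odd regular $p$ we have $h_0=h_2=0$, so $h_1=1$ by the Euler characteristic formula. In both cases $J$ has two generators, so it is free of rank $2$. Since $\Omega^\infty\Sigma^2KO=\mathrm{Sp}/\mathrm U$, we conclude that
$$\widetilde H_*(\mathbb Z/p^m)\simeq H_*(\mathrm{Sp}/\mathrm U\times\mathrm{Sp}/\mathrm U,\ \mathbb Z/p^m).$$

**7.3. Case of level one, $p=2$.** Put $X_0=\tau_{\ge1}\mathrm{KSp}(\mathbb Z)^\wedge_2$ and $Y_0=LX_0$. The homology of $\Omega^\infty X_0$ with $\mathbb Z/2^m$-coefficients is the stable homology of $\mathscr A_g$.

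The map $\mathrm{GW}(\mathbb Z)\to\mathrm{GW}(\mathbb Z[1/2])$ is a $2$-local isomorphism in positive degrees [C+]. By §4.1, it follows that $X_0=\tau_{\ge2}Y_0$ and $[X_0,X_0]=[Y_0,Y_0]$.

The map $h:Y_0\to L\mathrm{GW}(\mathbb R)=KU$ is induced by the functor $\mathrm{Lie}:\coprod\mathscr A_g\to\coprod B\mathrm{GL}_g$, which is defined over $\mathbb Q$. Hence $h\sigma=\psi^{\chi(\sigma)}h$.

**Theorem 7.3.1.** *Each $\sigma\in G_{\mathbb Q}$ acts on $Y_0$ as the unique homotopy class satisfying $h\sigma=\psi^{\chi(\sigma)}h$. Consequently the action on $\varinjlim_gH_*(\mathscr A_{g,\overline{\mathbb Q}},\mathbb Z/2^m)$ factors through $\mathrm{Gal}(\mathbb Q(\mu_{2^\infty})/\mathbb Q)$.*

*The action on $\mathrm{KSp}_{4k-2}(\mathbb Z;\mathbb Z_2)$ is by $\chi^{2k-1}$, and the action on $\mathrm{KSp}_{4k-1}(\mathbb Z;\mathbb Z_2)$ is by $\chi^{2k}$. In particular, every $\sigma$ with $\sigma\sqrt2=-\sqrt2$ acts on $\mathrm{KSp}_{8j+3}(\mathbb Z;\mathbb Z_2)\simeq\mathbb Z/16$ as multiplication by $9$.*

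*Proof.* Berrick and Karoubi [BK] identify $B\mathrm{Sp}(\mathbb Z[1/2])^+$, after $2$-completion, with the homotopy pullback of
$$B\mathrm{Sp}(\mathbb F_3)^+\to B\mathrm{Sp}\leftarrow B\mathrm U.$$
They deduce that its homotopy groups are $\mathbb Z_2$ in degree $4k-2$, finite in degree $4k-1$, and $\mathbb Z/16$ in degree $8j+3$. In the other positive degrees they have order at most $2$.

By Friedlander [Fr], the first map has fiber $\mathrm{Sp}$. By [Bou], the fiber of $h$ is therefore $\Sigma^{-1}KSp$. We get a cofiber sequence
$$Y_0\xrightarrow{h}KU\xrightarrow{\theta}KSp.$$
The map $\theta$ is non-zero on $\pi_{4k}$ for all $k\ge1$, since $\pi_{4k-1}Y_0$ is finite.

Consider the exact sequence
$$0=[KU,KSp]_1\to[Y_0,KSp]_1\to[KSp,KSp]\xrightarrow{\theta^*}[KU,KSp].$$
An element of $\ker\theta^*$ vanishes on $\pi_{4k}KSp$ for all $k\ge1$. It is thus a power series in $\Lambda^+\simeq\mathbb Z_2[[T]]$ with infinitely many zeros, so it is zero. Hence $[Y_0,\Sigma^{-1}KSp]=0$, and $h_*:[Y_0,Y_0]\to[Y_0,KU]$ is injective. This proves the uniqueness and the statement about homology.

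On $\pi_{4k-2}Y_0\simeq\mathbb Z_2$ the map $h$ is injective, so the action is by $\chi^{2k-1}$. Next, extend $(\sigma,\psi^{\chi(\sigma)})$ to a self-map of the cofiber sequence. Since $\theta$ is non-zero on $\pi_{4k}$, this self-map acts on $\pi_{4k}KSp\simeq\mathbb Z_2$ by $\chi(\sigma)^{2k}$. The group $\pi_{4k-1}Y_0$ is a quotient of $\pi_{4k}KSp$, so the same holds there. Finally, if $k$ is odd and $a\equiv\pm3\pmod 8$, then $a^{2k}\equiv9\pmod{16}$. ∎
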